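\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\sR}{\mathsf R}
\newcommand{\tq}{\widetilde q}
\newcommand{\sss}{\mathrm{ss}}

\title{Frobenius structures on globally nilpotent $q$-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $q$-analogue of Dwork's conjectures on globally nilpotent differential equations. Consider a linear $q$-difference system over a number field, with singularities at constant multiples of powers of $q^{1/N}$, whose curvature is unipotent at almost all roots of unity of order prime to $N$. For almost all primes $p$ the system is $p$-adically solvable, and its semisimplification has a strong Frobenius structure. The same holds for the differential equation obtained by confluence. Neither rigidity nor a geometric origin is assumed. The confluent limits at the $p$-power roots of unity play the role of Frobenius antecedents, and we show that they lie in finitely many isomonodromic families.
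\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper gives a general existence theorem for Frobenius structures on $p$-adic $q$-difference equations.

\subsection*{A motivation: two conjectures of Dwork}
A differential equation over a number field is \emph{globally nilpotent} if its $p$-curvature is nilpotent for almost all $p$. By a theorem of Katz \cite{Ka} it then has regular singularities with rational exponents. Two conjectures going back to Dwork ask for much more (cf.\ \cite{Dw,DGS,An}). For almost all $p$ the equation should be \emph{solvable}, that is, have generic radius of convergence $1$; in particular it should be a $G$-operator. If it is irreducible, it should also have a \emph{strong Frobenius structure} for almost all $p$. These properties are known for equations coming from geometry and for rigid equations (cf.\ \cite{Cr,EG}). To our knowledge both conjectures are open.

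\subsection*{The work of Andr\'e, Di Vizio and Pulita}
For $q$-difference equations the $p$-curvature is replaced by the curvature at a root of unity. Equations with trivial curvatures are understood: this is the $q$-analogue of Grothendieck's conjecture, proved by Di Vizio \cite{DV1} and Di Vizio--Hardouin \cite{DVH}. Unipotent curvatures are studied in \cite{DV3,DVH}, with the analogue of Katz's regularity theorem.

On the $p$-adic side, Andr\'e and Di Vizio \cite{ADV} proved a local monodromy theorem for $q$-difference equations with Frobenius structure. Pulita \cite{Pu} showed that solvable $q$-difference equations are equivalent to solvable differential equations, compatibly with Frobenius, and attached a tangent connection to every root of unity. In these theories solvability, or the Frobenius structure, is a hypothesis. For algebraic $q$-difference equations, Frobenius structures have been obtained from explicit formulas in examples of hypergeometric type (cf.\ \cite{Sh,Sm}; a variant of the notion is studied in \cite{VM}). We derive both hypotheses from the curvatures alone.

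\subsection*{Globally nilpotent $q$-difference equations}
Let $K\subset\C$ be a number field, let $u$ be a variable, and put $q=u^N$. Let $M$ be the module defined by a system
\[
Y(qx)=A(u,x)\,Y(x),\qquad A\in GL_n(K(u,x)).
\]
We write $A_m(u,x)=A(u,q^{m-1}x)\cdots A(u,qx)A(u,x)$.

\begin{definition}
The module $M$ is \emph{globally nilpotent} if, for all but finitely many roots of unity $\zeta$ of order $m$ prime to $N$, the \emph{curvature} $A_m(\zeta,x)$ is unipotent. It has \emph{constant singularities} if, in some basis, the poles of $A^{\pm1}$ other than $x=0,\infty$ have the form $x=tu^k$ with $t\in K^\times$, $k\in\Z$.
\end{definition}

Both properties survive when $u$ is replaced by one of its roots. We therefore assume that $N$ kills the roots of unity of $K$. We shall see (Proposition \ref{normal}) that a module with these two properties has a basis in which
\begin{equation}\label{nf}
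A^{\pm1}=\frac{P^\pm(u,x)}{\prod_{j=1}^d\prod_{|k|\le e}(x-t_ju^k)^e},\qquad A=I+(q-1)G(x)+O((q-1)^2).
\end{equation}
Here the $t_j\in K^\times$ are distinct, and $P^\pm$ is a polynomial in $x$, of degree at most that of the denominator, with coefficients regular at $u=1$. The \emph{confluent limit} of $M$ is the differential module
\[
V:\qquad x\,\frac{dY}{dx}=G(x)\,Y .
\]

A prime $p$, together with an embedding $K\subset\C_p$, is \emph{good} if:
\begin{itemize}
\item $p\nmid N$, and the $t_j$ are units with distinct reductions;
\item $P^\pm$ is the quotient of an integral polynomial matrix by an integral polynomial $f(u)$ such that $f(1)$ is a unit.
\end{itemize}
Almost all primes are good. For a good prime set
\[
X_\rho=\{\rho\le|x|\le\rho^{-1},\ |x-t_j|\ge\rho\text{ for all }j\},\qquad
\cO^\dagger=\bigcup_{\rho<1}\cO(X_\rho),
\]
and $D=\{|u-1|<1\}$. Over $\cO^\dagger$ we obtain a differential module $V^\dagger$ and, for $u\in D$, a $q$-difference module $M_u$. If $Q$ is a power of $p$ with $|t_j^Q-t_j|<1$ for all $j$, then $\varphi_Q:x\mapsto x^Q$ acts on $\cO^\dagger$. The module $\varphi_Q^*M_u$ is defined by the matrix $A_Q(u,x^Q)$. A \emph{Frobenius structure} on a module $E$ is an isomorphism $\varphi_Q^*E\cong E$ for some such $Q>1$. We write $E^\sss$ for the semisimplification.

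\begin{theorem}\label{main}
Let $M$ be globally nilpotent with constant singularities. Let $p$ be a good prime and let $u\in D-\mu_{p^\infty}$.
\begin{enumerate}
\item[(i)] $V$ has regular singularities with rational exponents, and the traces of its monodromy are algebraic numbers.
\item[(ii)] $V^\dagger$ is solvable. The module $M_u$ is the $q$-deformation, in the sense of \cite{Pu}, of a solvable differential module $V_u$, and $V_u^\sss\cong(V^\dagger)^\sss$.
\item[(iii)] $(V^\dagger)^\sss$ and $M_u^\sss$ have Frobenius structures, for a power $Q$ of $p$ independent of $u$.
\item[(iv)] The irreducible constituents of $V$ over $\overline\Q(x)$ remain irreducible over $\cO^\dagger$. In particular, if $V$ is irreducible over $\overline\Q(x)$, then $V^\dagger$ and $M_u$ have Frobenius structures: there is $H\in GL_n(\cO^\dagger)$ with
\[
H(qx)\,A(u,x)=A_Q(u,x^Q)\,H(x).
\]
\end{enumerate}
\end{theorem}

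Thus both conjectures hold for these $q$-difference equations, and for every differential equation that is the limit of one of them. We do not treat singularities depending on $q$ in a more general way. Nor do we claim that every globally nilpotent differential equation is such a limit.

\subsection*{Roots of unity and Frobenius antecedents}
As $u$ tends to a root of unity of order $m$, the module $M$ tends to the pull-back by $x\mapsto x^m$ of a differential module $V_m$, with $V_1=V$. The proof rests on two facts.

The first is $p$-adic. If $m$ is a power of $p$, then $1$ and $\mu_m$ lie in the same disk $D$. Analytic continuation in $u$ shows that $V_m$ is a Frobenius antecedent of $V$, up to semisimplification.

The second is complex. Write $q=e^{2\pi i\tau}$. For small $\tau$, the connection matrices of $M$ define a dual difference equation with parameter $\tq=e^{-2\pi i/\tau}$, and with coefficients that depend holomorphically on $\tau$. A uniqueness theorem of Carlson type shows that this equation is globally nilpotent for each \emph{fixed} value of its coefficients. Such equations have no moduli, so the coefficients are essentially constant. Since $\tq$ takes the same value at all the points $\tau=N/m$ with $m\equiv1\pmod N$, the corresponding $V_m$ lie in finitely many isomonodromic families.

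The sequence of antecedents of $V$ must therefore repeat, and this is the Frobenius structure.

\subsection*{Borrowed ideas}
Canonical solutions in strips, and their local connection matrices, follow Krichever \cite{Kr}. The confluence of connection matrices to monodromy is due to Sauloy \cite{Sa}. The passage from $q$ to $\tq$ is the subject of \cite{GW}, where modularity is proved for several explicit equations. The argument of Section 2 is modelled on \cite{Ka}. In Section 5 we use the $q$-Taylor series of \cite{DV2,Pu}, and polynomial projectors in the manner of \cite{Ke}. The deduction of a Frobenius structure from a finiteness statement is the method of \cite{Cr,EG} for rigid connections.

\subsection*{Structure of the paper}
Section 1 fixes notation. In Section 2 we construct the modules $V_m$. Section 3 introduces the dual equation and proves that $M$ is isomonodromic in $q$. In Section 4 we compare the $V_m$ with each other. Section 5 contains the $p$-adic continuation. In Section 6 we prove Theorem \ref{main} and give examples.

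\section{Notation}

We set $\delta=x\,d/dx$, $\Sigma=\{t_1,\dots,t_d\}$ with $d\ge1$, and $U=\mathbb G_m-\Sigma$. If $m$ is prime to $N$, the $t_j^m$ are distinct. The module $M$ is $K(u,x)^n$ with the operator $\sigma v=A^{-1}v(qx)$, whose fixed vectors are the solutions. The \emph{matrix} of an operator is formed by its values on the basis vectors $e_i$, and norms and pole orders of operators refer to this matrix. The letters $C,c$ denote positive constants when they occur in estimates.

\subsection{Lattices}
The first lemma is essentially due to G\'erard and Levelt \cite{GL}.

\begin{lemma}\label{sat}
Let $F$ be a discretely valued field with valuation ring $\cO$. Let $\Theta$ be an additive operator on $F^n$ such that $\Theta(fv)=\alpha(f)\Theta v+\beta(f)v$, with $|\alpha(f)|=|f|\ge|\beta(f)|$. If $\sup_k|\Theta^k|<\infty$, then $\Lambda=\sum_{k,i}\cO\,\Theta^ke_i$ is a $\Theta$-stable lattice, and $|\Theta^k|\le\max(1,|\Theta|)^{n-1}$ for all $k\ge0$.
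\end{lemma}

\begin{proof}
Let $\Lambda_k$ be spanned by the $\Theta^le_i$ with $l\le k$. The images of the $\Lambda_k$ in the $n$-dimensional space $\Lambda/\mathfrak m\Lambda$ are nonzero, and increase strictly until they fill it. Hence $\Lambda_{n-1}=\Lambda$ by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{lat}
Let a derivation act on a discrete valuation ring and kill a uniformizer $\varpi$. The reductions of two stable lattices in a differential module over the fraction field have the same semisimplification.
\end{lemma}

\begin{proof}
One reduces to $\varpi\Lambda\subset\Lambda'\subset\Lambda$. Both reductions are then extensions formed from $\Lambda/\Lambda'$ and $\Lambda'/\varpi\Lambda$.
\end{proof}

\subsection{$p$-adic differential modules}\label{padicnot}
A differential module $(E,\nabla)$ for $\delta$ is \emph{solvable} if the matrices of $\binom\nabla k$ have Gauss norm at most $e^{o(k)}$. This property is stable under subquotients, duals and extensions. The ring $\cO^\dagger$ is principal and has no nontrivial $\delta$-stable ideal. Hence submodules and morphisms of differential modules can be computed over its fraction field.

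The $q$-\emph{deformation} of a solvable module over $\cO^\dagger$ is the same module with the operator $\sum_k\binom\nabla k(q-1)^k$. This is the deformation functor of \cite{Pu}; it commutes with $\varphi_Q^*$. If $q$ is not a root of unity, then $\nabla=\lim_k(\sigma^{p^k}-1)/(q^{p^k}-1)$. So a module and its deformation have the same submodules.

\section{Confluence at a root of unity}

\subsection{Confluent operators}\label{conf}
Let $k$ be a field of characteristic $0$, and let $R$ be the ring of functions on the complement in $\mathbb P^1_k$ of a nonempty finite subset of $\mathbb G_m$. Let $B\in GL_n(R[[h]])$, and put
\[
Sv=B^{-1}v(e^hx),\qquad \Delta=(S-1)/(e^h-1).
\]

\begin{definition}
$S$, or $B$, is \emph{confluent} if the powers of $\Delta$ have poles of bounded order at $h=0$.
\end{definition}

By Lemma \ref{sat} these orders are then at most $n-1$, and the $\Delta^le_i$ span a lattice $\Lambda$ over $k(x)[[h]]$. Put $L=\Lambda\cap R[[h]][1/h]^n$. Then $L/hL$ is finite and torsion free over the principal ring $R$, so $L$ is free over $R[[h]]$. Truncating a basis, we find $g\in M_n(R[h^{\pm1}])$ whose columns form a basis of $L$.

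We have $S\equiv1\pmod h$ on $L$. Hence $\nabla=h^{-1}\log S$ is a connection on $L$ for $\delta$, congruent to $\Delta$ modulo $h$. For $k\subset\C$, its horizontal sections with analytic coefficients are the vectors fixed by $S$. They form a local system of free $\C[[h]]$-modules of rank $n$, whose monodromy we call the \emph{formal monodromy}. Modulo $h$ this is the monodromy of $L/hL$.

\subsection{Existence of the limits}
From now on $M$ is globally nilpotent with constant singularities.

\begin{proposition}\label{limit}
Let $\zeta$ be any root of unity of order $m$ prime to $N$. The powers of $\Delta=(\sigma^m-1)/(q^m-1)$ have poles of bounded order at $u=\zeta$. The connection induced by $\Delta$ on the reduction of the lattice they span has regular singularities with rational exponents.
\end{proposition}

\begin{proof}
Let $\ell$ be a large prime and $\eta$ a primitive $\ell$-th root of unity. Specialize $u$ to $\zeta\eta$, and give $K(\zeta,\eta)(x)$ a Gauss norm above $\ell$. For a fixed $f\in K(\zeta)(u,x)^\times$ and $\ell$ large,
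\begin{equation}\label{spec}
|f(\zeta\eta,x)|=|\eta-1|^{\operatorname{ord}_{u=\zeta}f}.
\end{equation}
Now $q^m$ is a primitive $\ell$-th root of unity, and the operator
\begin{equation}\label{nilp}
\prod_{i=0}^{\ell-1}\Bigl(\Delta-\frac{q^{mi}-1}{q^m-1}\Bigr)=\frac{\sigma^{m\ell}-1}{(q^m-1)^\ell}
\end{equation}
is nilpotent. So the specialized $\Delta$ satisfies a monic equation with integral constant coefficients, and its powers are bounded. Let $\nu\ge0$ bound the pole order of $\Delta$ at $\zeta$. Lemma \ref{sat} gives $|\Delta^k|\le|\eta-1|^{-\nu(n-1)}$. Fixing $k$ and using \eqref{spec}, we see that $\Delta^k$ has a pole of order at most $\nu(n-1)$.

In a basis of the lattice the matrix of $\Delta$ is regular at $\zeta$, and its value there defines a connection $\nabla_0$. For large $\ell$, its values at $\zeta$ and $\zeta\eta$ are integral and congruent. Reducing \eqref{nilp}, we find that $\nabla_0^\ell-\nabla_0$ is nilpotent modulo every place above $\ell$. Thus $\nabla_0$ is globally nilpotent, and Katz's theorem \cite[13.0]{Ka} applies.
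\end{proof}

\begin{proposition}\label{normal}
$M$ has a basis in which \eqref{nf} holds.
\end{proposition}

\begin{proof}
At almost every root of unity of order prime to $N$, a power of $\sigma$ is unipotent. There the $\sigma^k$, $k\in\Z$, have bounded pole order at $x=0$. By Lemma \ref{sat} the bound is independent of the root of unity, so it holds for generic $u$. Hence there is a lattice at $x=0$ preserved by $\sigma^{\pm1}$, and likewise at $x=\infty$. Proposition \ref{limit} gives a lattice at $u=1$ on which $\sigma\equiv1$.

Let $\cO=K[u]_{(u-1)}$. These three lattices, together with the given one along the other divisors, define a reflexive sheaf on the regular surface $\mathbb P^1_{\cO}$, hence a vector bundle. It is free on the complement of $x=t_1$, since projective modules over $\cO[X]$ are free (Seshadri). In a basis, $A^{\pm1}$ is regular outside finitely many divisors $x=t_ju^k$, and $A\equiv I$ modulo $u-1$.
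\end{proof}

We fix such a basis.

\subsection{The modules $V_m$}\label{Vm}
Let $\zeta$ have order $m$ prime to $N$, with $P^\pm$ regular at $\zeta$. Put $u=\zeta e^{h/N}$. By Proposition \ref{limit}, \S\ref{conf} applies to $\sigma^m$, with parameter $mh$ and with the finite set $\mu_m\Sigma$. We obtain a module $L_\zeta$ with connection $\nabla=(mh)^{-1}\log\sigma^m$. It is stable under $\sigma$, which commutes with $\Delta$.

The operator $\sigma e^{-h\nabla}$ has order $m$, commutes with $\nabla$, and acts on functions by $x\mapsto\zeta^Nx$. So $L_\zeta$ descends along $x\mapsto x^m$, and the descent datum on horizontal sections is $\sigma$.

\begin{definition}
For $\zeta=e^{2\pi i/m}$, we let $V_m$ be the regular singular connection on $\mathbb G_m-\{t_1^m,\dots,t_d^m\}$ obtained by descending $L_\zeta/hL_\zeta$.
\end{definition}

For $m=1$ the lattice is the standard one, and $V_1=V$.

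\section{The dual equation}

\subsection{Nilpotent germs}
We need a class of equations slightly larger than that of the introduction. Put
\[
\sR=\{m/b:\ \gcd(m,b)=1,\ b>0,\ b\equiv0,\ m\equiv1\ (\mathrm{mod}\ N)\}.
\]
This set is dense in $\mathbb R$ and stable under $\Z$. In this section $q=e^{2\pi i\tau}$, $h=2\pi i\tau$ and $r=1/\tau$.

\begin{definition}
A \emph{nilpotent germ} is a matrix $A(\tau,x)$ such that
\[
A^{\pm1}=\frac{P^\pm(\tau,x)}{\prod_{j=1}^d\prod_{a\in I_j}(x-t_je^{2\pi ia\tau})^e},
\]
where the $t_j\in\C^\times$ are distinct, the $I_j\subset\C$ are finite, and $P^\pm$ is holomorphic near $\tau=0$ and polynomial in $x$ of degree at most that of the denominator. We require that:
\begin{enumerate}
\item[(a)] $A$ is confluent;
\item[(b)] for every $r_1\in\sR$ and all large $r=m/b\in r_1+\Z$, the curvature $A_m(1/r,x)$ is unipotent.
\end{enumerate}
\end{definition}

The module $M$ gives a nilpotent germ, by putting $u=e^{2\pi i\tau/N}$.

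\begin{theorem}[Isomonodromy]\label{iso}
The traces of the formal monodromy of a nilpotent germ are constants. They belong to a countable subset of $\C$ depending only on $n,N,e$ and the $I_j$. If the $I_j$ are contained in $\Q$, they are algebraic.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Canonical solutions}
Put $x=e^{2\pi iz}$ and $t_j=e^{2\pi iz_j}$. We can choose the numbering, the $z_j$, a number $\kappa$ with $\operatorname{Re}\kappa=1$, and points $o_0,\dots,o_d=o_0+1$, so that $\operatorname{Re}(\kappa z)$ increases strictly along
\[
o_0,\ z_1,\ o_1,\ \dots,\ z_d,\ o_d .
\]
The lines through the $o_j$ with direction $\omega=i\bar\kappa$ separate the singular points $z_j+\Z$. These points lie in a horizontal band. So the lines with a direction $\omega'$ close to $\omega$ separate them in the same way, at a distance bounded below.

Let $g$ be as in \S\ref{conf}. Outside any fixed neighbourhood of the singular points, $g$ is invertible for small $\tau\ne0$, and
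\begin{equation}\label{close}
A^g:=g(z+\tau)^{-1}A\,g(z)=I+O(\tau)
\end{equation}
uniformly, since the image of this region is relatively compact in $\mathbb P^1-\Sigma$.

Fix a small $\varepsilon>0$. Call $\omega'$ \emph{adapted} to $\tau$ if it is close to $\omega$ and $\varepsilon<\arg(\omega'/\tau)<\pi-\varepsilon$. The small $\tau$ having an adapted direction fill a sector $\mathcal S$ of opening $>\pi$, which contains the small positive reals.

\begin{lemma}\label{can}
For $\tau\in\mathcal S$ there are invertible meromorphic solutions $F_j$ of $F(z+\tau)=A\,F(z)$, holomorphic in $\tau$, with the following properties. The matrix $g^{-1}F_j$ equals $I$ at $o_j$. On a strip of fixed width around any adapted line through $o_j$, this matrix and its inverse are holomorphic and $O(e^{C|z|})$, uniformly in $\tau$. Moreover $F_d(z)=F_0(z-1)$.
\end{lemma}

\begin{proof}
Write $z=o_j+\tau\xi$ and $\xi=s+\lambda\nu$, where $s,\lambda$ are real and $\nu$ is the unit vector along $\omega'/\tau$. Consider holomorphic functions $\phi$ on $|s|<1$, with the norm $\sup e^{-\mu|\lambda|}|\phi|$, where $\mu>0$ is small. For $s_0\in\{-2/3,-1/3\}$ and $s_0<s<s_0+1$ put
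\[
(J\phi)(\xi)=\frac1{2i}\int_{s_0+\mathbb R\nu}\bigl(\cot\pi(\xi'-\xi)-\cot\pi\xi'\bigr)\phi(\xi')\,d\xi'.
\]
The two expressions agree on their common domain. By the residue theorem $J\phi$ extends to $-1<s<2$, with $(J\phi)(\xi+1)-(J\phi)(\xi)=\phi(\xi)$ and $(J\phi)(0)=0$.

For $|s|\le1/2$ we can choose $s_0$ so that the poles stay away from the contour. The kernel is then bounded between the heights of $0$ and $\xi$, and decays exponentially beyond them. With the functional equation this gives $\|J\|\le C/\mu$.

Take $\mu=C_1|\tau|$ with $C_1$ large. By \eqref{close}, $F\mapsto I+J((A^g-I)F)$ is a contraction. Its fixed point solves the equation for $A^g$ and is $O(e^{C|z|})$. The equation extends it to a strip of fixed width in $O(1/|\tau|)$ steps, at the cost of a constant factor. Multiplying by $g$ and using the equation for $A$, we extend it meromorphically to $\C$.

A holomorphic $\tau$-periodic function that is $O(e^{C|z|})$ along the strip is constant when $\tau$ is small. This has three consequences. First, the same construction for the adjoint equation gives the inverse matrix. Second, the solution is unique, so $F_d(z)=F_0(z-1)$. Third, it does not depend on $\omega'$: by \eqref{close} it continues with the same growth across the double cone between two adapted lines.

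Finally, when $\tau$ varies near a given value we may keep $\nu$ and $\mu$ fixed. The contraction then acts on a fixed Banach space and is holomorphic in $\tau$.
\end{proof}

\subsection{Connection matrices}
The matrix $T_j=F_j^{-1}F_{j-1}$ is $\tau$-periodic. We view it as a function $T_j(w;\tau)$ of $w=e^{2\pi ir(z-z_j)}$.

\begin{lemma}\label{growth}
$T_j^{\pm1}$ is rational in $w$, regular at $0$ and $\infty$, with poles of order at most $e\cdot\#I_j$ at the points $e^{2\pi ia}$, $a\in I_j$, and no others. The coefficients of its numerator are holomorphic on $\mathcal S$ and of size at most $e^{o(|r|)}$.
\end{lemma}

\begin{proof}
We continue $F_{j-1}$ to the next line by the equation. The only poles met are the $z_j+a\tau$. Far from $z_j$ the continuation gives $T_j^{\pm1}=O(e^{C|z|})$, by \eqref{close}, so $w=0,\infty$ are regular points.

For small $\epsilon>0$, continue along the two lines parallel to $\tau$ at distance $\epsilon$ from $z_j$. This gives
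\begin{equation}\label{circle}
T_j^{\pm1}=O_\epsilon(1)\quad\text{on the circles }|w|=e^{\pm2\pi\epsilon|r|}.
\end{equation}
By Cauchy's inequalities the coefficients of the numerator are $O_\epsilon(e^{C\epsilon|r|})$, with $C$ independent of $\epsilon$.
\end{proof}

By \eqref{circle} and the maximum principle, $T_j(0)^{\pm1}$ and $T_j(\infty)^{\pm1}$ are bounded. Multiplying $F_1,\dots,F_{d-1}$ on the right by matrices independent of $z$, we may therefore assume that $T_j(\infty)=I$ for $j<d$, without losing Lemma \ref{growth}.

Let $T=(T_1,\dots,T_d)$ be any tuple with these poles and this normalization. For any $r\in\C$ put
\[
\tq=e^{-2\pi ir},\qquad v_j=e^{-2\pi irz_j},\qquad C_r(y)=T_d(yv_d)\cdots T_1(yv_1).
\]
We call $Y(\tq y)=C_r(y)Y(y)$ the \emph{dual equation}. For $T=T(\tau)$, $r=1/\tau$ and $y=e^{2\pi irz}$, we have $C_r(y)=F_0(z-1)^{-1}F_0(z)$. Hence
\begin{equation}\label{dual}
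F_0(z-b)^{-1}F_0(z)=C_r(\tq^{\,b-1}y)\cdots C_r(y)\qquad(b\ge1).
\end{equation}
If $r=m/b$, then $F_0(z)=A_m(z)F_0(z-b)$. \emph{So the curvature of the dual equation is conjugate to the curvature of $A$.}

\begin{definition}
$Z$ is the affine variety of tuples $T$ whose dual equation has unipotent curvature at every $r\in\sR$.
\end{definition}

Fix $r_1\in\sR$. On $r_1+\Z$ the number $\tq$ is constant, and unipotence is expressed by finitely many equations
\[
\sum_{\nu\in\Z^d}c_\nu(T)\,e^{-2\pi ir\,\nu\cdot z}=0,\qquad \nu\cdot z=\textstyle\sum_j\nu_jz_j,
\]
with polynomial $c_\nu$. Group the terms according to the class of $\nu\cdot z$ modulo $\Z$. Within a class, the exponentials differ by roots of unity independent of $r$. We obtain
\begin{equation}\label{group}
\sum_i\widetilde c_i(T)\,e^{\lambda_ir}=0,\qquad\text{with the $\lambda_i$ distinct modulo $2\pi i\Z$}.
\end{equation}
Thus $Z$ is defined by the equations $\widetilde c_i=0$. These depend on the $z_j$ only through the integral linear relations between $1,z_1,\dots,z_d$. So, for given $n,N,e,I_j$, only countably many varieties $Z$ occur. They are defined over $\overline\Q$ if the $I_j$ are contained in $\Q$.

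\subsection{Freezing the coefficients}

\begin{lemma}\label{carlson}
Let $c_1,\dots,c_s$ be holomorphic and of size at most $e^{o(|r|)}$ in a sector at infinity of opening $>\pi$, which contains the positive real direction. Let the $\lambda_i$ be distinct modulo $2\pi i\Z$. If $\sum_ic_i(r)e^{\lambda_ir}=0$ for all large $r\in r_1+\Z$, then all $c_i$ vanish.
\end{lemma}

\begin{proof}
Translating, we may assume $r_1=0$. The series $f_i(X)=\sum_{k\ge k_0}c_i(k)X^k$ converges for $|X|<1$. It equals, up to sign,
\[
\int c_i(r)\,\frac{X^r}{e^{2\pi ir}-1}\,dr\qquad(0<\arg X<2\pi),
\]
taken along two rays from $k_0-\frac12$ on either side of the real axis. So $f_i$ continues analytically across the unit circle, except possibly at $1$.

By hypothesis $\sum_if_i(e^{\lambda_i}X)$ is a polynomial. Among the nonzero $c_i$ choose one with $\operatorname{Re}\lambda_i$ maximal. The other terms of the sum are analytic at $X=e^{-\lambda_i}$, so $f_i$ is analytic at $1$. Hence $c_i(k)=O(e^{-\epsilon k})$ for some $\epsilon>0$.

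Cartwright's theorem \cite[Ch.~10]{Bo} says that a function with indicator at most $a\cos\theta+b|\sin\theta|$, $b<\pi$, in a sector around the positive axis is bounded on that axis if it is bounded at the integers. So $c_i(r)e^{\epsilon r}$ is bounded on the axis. By Phragm\'en--Lindel\"of, $c_i$ decays exponentially in a closed sector of opening $\pi$. Such a function is zero, a contradiction.
\end{proof}

By condition (b) and \eqref{dual}, equation \eqref{group} holds for $T=T(1/r)$ and all large $r\in r_1+\Z$. Lemmas \ref{growth} and \ref{carlson} now give
\begin{equation}\label{inZ}
T(\tau)\in Z\qquad\text{for all }\tau\in\mathcal S .
\end{equation}

\subsection{Rigidity}
By the \emph{traces of $T$} we mean the traces of all words in the matrices $T_j(w)^{\pm1}$, with $w$ in the complement of the allowed poles.

\begin{proposition}\label{rigid}
The traces are constant on each irreducible component of $Z$.
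\end{proposition}

\begin{proof}
It suffices to treat a family over a smooth connected affine curve $\Gamma\to Z$, with smooth completion $\overline\Gamma$. Let $\sigma_r$ be the operator of the dual equation on $\C(\Gamma)(y)^n$.

\emph{Step 1: extension to $\overline\Gamma$.} A point of $\overline\Gamma-\Gamma$ defines a Gauss valuation on $\C(\Gamma)(y)$. The norms $|\sigma_r^{\pm1}|$ are bounded independently of $r$. For $r\in\sR$ a power of $\sigma_r$ is unipotent. By Lemma \ref{sat}, $|\sigma_r^k|\le C$ for all $k\in\Z$ and $r\in\sR$.

For each $k$ this inequality expresses the vanishing of finitely many entire functions of $r$. It therefore holds for every $r\in\C$. So for every $r$ there is a lattice preserved by $\sigma_r^{\pm1}$ at each point of $\overline\Gamma-\Gamma$.

Fix $r$ with $|\tq|<1$. These lattices extend the trivial bundle on $\Gamma\times\mathbb P^1$ to a reflexive sheaf, hence a vector bundle $\mathcal E$, on $\overline\Gamma\times\mathbb P^1$. The operator $\sigma_r$ is an isomorphism of $\mathcal E$ away from finitely many divisors $y=\mathrm{const}\in\C^\times$.

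\emph{Step 2: Birkhoff's invariants.} The matrices $C_r(0)$ and $C_r(\infty)$ do not depend on $r$. Their eigenvalues are roots of unity, by the definition of $Z$, so they are not resonant. Hence there are unique matrices $H_0,H_\infty$, holomorphic near $y=0,\infty$ respectively and equal to $I$ there, with
\[
H_\bullet(\tq y)\,C_r(\bullet)=C_r(y)\,H_\bullet(y)\qquad(\bullet=0,\infty)
\]
(cf.\ \cite{Sa}). They depend holomorphically on parameters, and continue by this equation outside the $\tq^{\,\Z}$-orbits of the poles.

The same construction applies in local frames of $\mathcal E$. By uniqueness, $H_\bullet(y)$ extends to an isomorphism $\mathcal E|_{\overline\Gamma\times\{\bullet\}}\to\mathcal E|_{\overline\Gamma\times\{y\}}$. Put $P=H_\infty^{-1}H_0$. Then $C_r(0)$ and all $P(y_1)^{-1}P(y_2)$ are holomorphic automorphisms of $\mathcal E|_{\overline\Gamma\times\{0\}}$. Since $\overline\Gamma$ is compact, the traces of words in them are constant on $\Gamma$.

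\emph{Step 3: the limit $\tq\to0$.} Take $r=-i\kappa\lambda$ with $\lambda\to+\infty$, and $y=w/v_j$ with $w$ fixed. By the ordering of the $z_i$, we have $yv_i\to0$ for $i>j$ and $yv_i\to\infty$ for $i<j$. Moreover $\tq yv_i\to0$ and $\tq^{-1}yv_i\to\infty$ for all $i$. Therefore
\[
C_r(y)\to C^{(j)}(w):=T_d(0)\cdots T_{j+1}(0)T_j(w),\qquad H_0(\tq y)\to I,\qquad H_\infty(y)\to I,
\]
and $P(y)\to C^{(j)}(w)^{-1}C_r(0)$. Since $C_r(0)=C^{(1)}(0)$, the traces of all words in the $C^{(j)}(w)^{\pm1}$ are constant on $\Gamma$. Finally $T_d=C^{(d)}$, and $T_j(w)=C^{(j)}(\infty)^{-1}C^{(j)}(w)$ for $j<d$.
\end{proof}

\subsection{Proof of Theorem \ref{iso}}
By \eqref{inZ} and Proposition \ref{rigid}, the traces of $T(\tau)$ are continuous in $\tau$ and take finitely many values. So \emph{they do not depend on $\tau$}. They lie in a countable set as stated, and they are algebraic when $Z$ is defined over $\overline\Q$. It remains to identify the traces of the formal monodromy with some of them.

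Let $\tau\to0^+$, and use the normalization of Lemma \ref{can}. Choose a path from $o_{j-1}$ to $o_j$ which follows the two lines and crosses horizontally, above or below $z_j$. Near this path $g^{-1}F_{j-1}$ is bounded.

Let $Y_k$ be the truncation at order $h^k$ of the formal fundamental solution in the basis $g$, normalized at $o_{j-1}$. Then $E=Y_k^{-1}g^{-1}F_{j-1}$ is bounded, and $E(z+\tau)-E(z)=O(\tau^{k+1})$. Taylor's formula and Cauchy's inequalities give
\[
\|E'\|\le O(\tau^k)+O(\tau)\,\|E'\|_+ ,
\]
where $\|\cdot\|_+$ is the supremum on a slightly larger domain. Iterating, we get $E'=O(\tau^k)$, and so $E=I+O(\tau^k)$. The same argument applies to $F_j$ along its line.

Hence the value of $T_j$ at the crossing is asymptotic, to all orders, to the formal transport along the path. By \eqref{circle} and the Schwarz lemma, this value differs from $T_j(0)$, or from $T_j(\infty)$, by $O(e^{-c/\tau})$.

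The loops composed of such paths generate $\pi_1(U)$. Thus every trace of the formal monodromy is the asymptotic expansion of a trace of $T(\tau)$, which is constant. \qed

\section{Variation of the root of unity}

\subsection{A family over a torus}
Apply Section 3 to the germ of $M$. The poles of the $T_j$ then lie in $\mu_N$. Put some $T(\tau)$ in block triangular form with irreducible diagonal blocks, and let $T^0\in Z$ be its block diagonal part. All the $T(\tau)$ have the traces of $T^0$. For $c\in\mathbb G_m^d$ put
\begin{gather*}
C_{r,c}(y)=T^0_d(yv_d/c_d)\cdots T_1^0(yv_1/c_1),\\
B_c(\tau',y)=C_{r,c}(\tq^{\,N-1}y)\cdots C_{r,c}(y),\qquad r=(1-\tau')/N .
\end{gather*}
We regard $B_c$ as a difference system with parameter $\tq^{\,N}=e^{2\pi i\tau'}$. At $\tau'=0$ its poles satisfy $y^N=c_j^Nt_j$.

Write $t=(t_1,\dots,t_d)$. For $k\in\Z$ we have $C_{r,t^k}=C_{r+k,1}$. Let $\T$ be the Zariski closure of $t^{\Z}$, which is also that of $\{t^k:k\ge k_0\}$ for any $k_0$. Let $\T^\circ\subset\T$ be the open set where the $c_j^Nt_j$ are distinct; it contains $t^{\Z}$. Put
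\[
\mathcal U=\{(c,y)\in\T^\circ\times\mathbb G_m:\ y^N\ne c_j^Nt_j\text{ for all }j\},\qquad \pi(y)=y^N .
\]

\begin{proposition}\label{transport}
Let $m=1+kN$ be large. Then $B_{t^k}$ is confluent, and the traces of its formal monodromy reduce, modulo $\tau'$, to those of the monodromy of $\pi^*V_m$.
\end{proposition}

\begin{proof}
Put $\tau=N/(m-\tau')$, so that $r=k+(1-\tau')/N$ and $m\tau-N=\tau\tau'$. At $\tau'=0$ we have $u=e^{2\pi i/m}$, and $y=e^{2\pi irz}$ satisfies $y^N=x^m$. For $\tau'$ near $0$, the matrix $F_0$ is holomorphic and invertible near every point $z$ outside the sets $z_j+\frac1m\Z$.

Let $B$ be the right side of \eqref{dual} for $b=N$ and $T=T(\tau)$. Then
\[
F_0(z+\tau)=A\,F_0(z),\qquad F_0(z+\tau\tau')=A_m\,F_0(z)\,B^{-1}.
\]
So in the frame $F_0$ the operator $\sigma$ becomes the translation by $\tau$, which fixes $y$. The operator $\sigma^m$, composed with the translation by $-N$, becomes $v\mapsto B^{-1}v(e^{2\pi i\tau'}y)$.

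Expand at $\tau'=0$. The entries are rational in $y$, so pole orders in $\tau'$ can be tested on any open set. Thus $B$ is confluent, because $\sigma^m$ is. By \S\ref{Vm}, the local system of $B$ over $\C((\tau'))$ is the pull-back by $\pi$ of the local system descended from $L_\zeta$.

Over $\C((\tau'))$ the tuple $T(\tau)$ has the traces of the semisimple tuple $T^0$. By the Brauer--Nesbitt theorem, a matrix in $GL_n(\C((\tau')))$ conjugates it to block triangular form with diagonal $T^0$. Then $B$ becomes block triangular with diagonal $B_{t^k}$. So $B_{t^k}$ is confluent, and its formal monodromy has the same traces as that of $B$.
\end{proof}

\begin{proposition}\label{family}
For every $c\in\T^\circ$, $B_c$ is a nilpotent germ. The traces of its formal monodromy are locally constant in $c$.
\end{proposition}

\begin{proof}
Confluence means that the powers of $\Delta$ have poles of order at most $n-1$. This is a Zariski closed condition on $c$, so it follows from Proposition \ref{transport}.

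If $1/\tau'=m'/b\in\sR$, then $r=(m'-b)/(Nm')$ belongs to $\sR$. The curvature of $B_c$ at $\tau'$ is that of $C_{r,c}$. Since $T^0\in Z$, it is unipotent for $c\in t^\Z$, hence for all $c\in\T$. So $B_c$ is a nilpotent germ.

Its sets $I_j$ have the form $\{-(z_l+i)/N:0\le i<N\}$, independently of $c$. By Theorem \ref{iso} the traces are constants, and they lie in a fixed countable set. It therefore suffices to show that they are holomorphic in $c$.

The $\Delta^le_i$ generate a finite module over the noetherian ring $\cO(\mathcal U)[[\tau']]$, and this module is stable under $\nabla$. Lift $\nabla$ to a finite free module mapping onto it. Modulo each power of $\tau'$, the lifted connection is a linear differential system in $y$ with coefficients holomorphic in $c$. Its transport is holomorphic in $c$, and it induces that of $B_c$.
\end{proof}

\subsection{Algebraic isomonodromic families}
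For $c\in\T^\circ$ let $W_c$ be the semisimple regular singular connection on the fibre $\mathcal U_c$ having the traces of Proposition \ref{family}. By Proposition \ref{transport},
\begin{equation}\label{Wc}
(\pi^*V_m)^\sss\cong W_{t^k}\qquad\text{for large }m=1+kN .
\end{equation}

\begin{lemma}\label{etale}
Every point of $\T^\circ$ has an \'etale neighbourhood $S$ such that the $W_c$ are the fibres of an algebraic vector bundle with integrable connection on $\mathcal U\times_{\T^\circ}S$.
\end{lemma}

\begin{proof}
Over a connected $S$, the family is a topological fibration with a section near $y=0$. Its fundamental group is therefore a semidirect product $\pi_1(\mathcal U_c)\rtimes\pi_1(S)$. By Proposition \ref{family}, $\pi_1(S)$ preserves the isomorphism class of the monodromy of $W_c$. After a finite \'etale cover it preserves the class of each irreducible summand.

For a summand of rank $l$, choose intertwiners in $SL_l(\C)$. They define a class in $H^2(\pi_1(S),\mu_l)$, which is the obstruction to extending the summand to the semidirect product. This group injects into $H^2(S(\C),\mu_l)=H^2_{\text{\'et}}(S,\mu_l)$, so the class vanishes on a smaller \'etale neighbourhood. The extended representation comes from a regular singular algebraic connection, by Deligne's Riemann--Hilbert correspondence \cite{De}.
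\end{proof}

\section{$p$-Adic continuation in $q$}

Fix a good prime $p$ and a field isomorphism $\C\cong\C_p$ extending the embedding of $K$. Only algebraic objects will be transported through it. The matrices $P^\pm$ are regular and bounded by $1$ on $D$, so \S\ref{Vm} applies at every $\zeta\in\mu_{p^\infty}$. Put
\[
\mathfrak d(u)=\Bigl(\frac{\log u}{u-1}\Bigr)^{n-1},\qquad \Omega_\rho=\{|u-1|\le\rho^\alpha\}\times X_\rho ,
\]
where $\alpha$ is a large integer. The function $\mathfrak d$ is analytic on $D$. It vanishes to order $n-1$ at each $\zeta\in\mu_{p^\infty}-\{1\}$, and nowhere else.

\subsection{Solvability}
Let $\nabla=h^{-1}\log\sigma$ be the formal connection of $M$ at $u=1$.

\begin{proposition}\label{solv}
There is a constant $C$ such that, for $\alpha>C$ and every $\rho<1$:
\begin{enumerate}
\item[(a)] the matrix of $\mathfrak d\binom\nabla k$ is analytic on $\Omega_\rho$, with norm at most $\rho^{-Ck}e^{o(k)}$;
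\item[(b)] $\sigma^j=\sum_k\binom\nabla k(q^j-1)^k$ on $\Omega_\rho$, for all $j\ge1$;
\item[(c)] the expansion of $\nabla$ at $\zeta\in\mu_{p^\infty}$ is the connection of $L_\zeta$;
\item[(d)] the coefficient of $h^i$ in the matrix of $\nabla$ has poles of order at most $C(i+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a_k$ be the matrix of the operator
\[
\prod_{i=0}^{k-1}\frac{\sigma-q^i}{q^k-q^i}.
\]
Let $\zeta\in\mu_{p^\infty}$ have order $m$. The denominator vanishes at $\zeta$ to order $\lfloor k/m\rfloor$. On $L_\zeta$, any $m$ consecutive factors of the numerator have product congruent to $\sigma^m-1\equiv0$ modulo $h$. So the operator preserves $L_\zeta$. Hence $a_k$ has a pole of order at most $n-1$ at $\zeta$, and none at $1$.

By \eqref{nf}, $a_k=N_k/(E_k\,(q;q)_k)$, where $(q;q)_k=\prod_{i=1}^k(1-q^i)$. Here $E_k$ is a product of $O(k)$ factors $q^ix-t_ju^l$, and $N_k$ is a polynomial in $x$, of degree at most $\deg E_k$, whose coefficients are analytic and bounded by $1$ on $D$. By the previous paragraph, the coefficients of $\mathfrak dN_k/(q;q)_k$ are analytic on $D$.

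Let $|\cdot|_s$ be the supremum norm on $|u-1|\le s$. If $v=v_p(i)$, then $|1-q^i|_s\ge\max(|p|^vs,s^{p^v})$. Hence
\[
-\log|(q;q)_k|_s\le k\sum_{v\ge0}p^{-v}\min\bigl(v\log p-\log s,\ -p^v\log s\bigr),
\]
and the sum tends to $0$ as $s\to1$. By the maximum principle, the coefficients of $\mathfrak dN_k/(q;q)_k$ are therefore at most $e^{o(k)}$ on every closed subdisk of $D$. It follows that $\|\mathfrak da_k\|\le\rho^{-Ck}e^{o(k)}$ on $\Omega_\rho$.

Define $b_k$ by
\[
\sum_kb_k(\xi-1)^k=\sum_la_l\prod_{i<l}(\xi-q^i).
\]
Then $b_k=\sum_{l\ge k}\gamma_{l,k}a_l$ with $\gamma_{l,k}\in(q-1)^{l-k}\Z[q]$. For $\alpha>C$ this series converges, and $\mathfrak db_k$ satisfies the same bound as $\mathfrak da_k$.

At $u=1$ we have $\sigma=q^\nabla$, so $a_l$ is the matrix of the $q$-binomial coefficient $\binom\nabla l_q$. The identity $\xi^j=\sum_l\binom jl_q\prod_{i<l}(\xi-q^i)$ holds for all $j\in\mathbb N$. Each of its coefficients in $\xi-1$ and $h$ is a polynomial identity in $j$. Hence $b_k$ is the matrix of $\binom\nabla k$, which proves (a).

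Assertion (b) holds formally at $u=1$, hence on $\Omega_\rho$. Take $j=m$ and expand at $\zeta$, where the $\binom\nabla k$ have bounded pole order. We get $\sigma^m=\exp(mh\nabla)$, which is (c).

Finally, the coefficient of $h^i$ in $a_l$ has poles of order $O(l+i)$, and only $l\le i+1$ contributes to the coefficient of $h^i$ in $b_1$. This gives (d).
\end{proof}

For $u\in D-\mu_{p^\infty}$ let $V_u$ be the fibre of $\nabla$ at $u$. Letting $\rho\to1$ in (a), we see that $V_u$ and $V^\dagger$ are solvable. By (b), $M_u$ is the $q$-deformation of $V_u$.

\subsection{Formal horizontal sections converge}
Let $W$ be a regular singular connection on $U$ whose irreducible constituents are among those of $V$. Let $\cN=\operatorname{Hom}(W,M)$, with its connection $\nabla$, and fix a basis of $W$ over $\cO(U)$. The module $W$ is solvable, and the matrices of $\binom\nabla k$ on its dual have poles of order $O(k)$. By the Leibniz rule, $\cN$ satisfies (a) and (d) of Proposition \ref{solv}.

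\begin{proposition}\label{cont}
For $\alpha$ large, every horizontal section of $\cN$ with entries in $\cO(U)[[h]]$ is a $\C_p((h))$-linear combination of horizontal sections analytic on every $\Omega_\rho$.
\end{proposition}

\begin{proof}
Fix a point of $\Sigma\cup\{0,\infty\}$, with local coordinate $y=x-t_j$, $x$ or $1/x$. Let $\theta$ be the action of $y\,d/dy$ on $\cN$, and let $n'$ be the rank of $\cN$.

By Theorem \ref{iso} and Proposition \ref{limit}, the local formal monodromy $\gamma$ satisfies $(\gamma^{N'}-1)^{n'}=0$ for some $N'$. Each $\cN/h^l\cN$ is regular singular, being an iterated extension of $\cN/h\cN$. Hence, on $(\cN/h^l\cN)\otimes\C_p((y))$, the eigenvalues of $\theta$ lie in $\frac1{N'}\Z$, and its Jordan blocks have size at most $n'$.

\emph{Step 1: projectors.} Put
\[
\Pi_k(X)=\prod_{i=1}^k\Bigl(1-\frac{N'^2X^2}{i^2}\Bigr)^{n'}=\pm\binom{N'X-1}k^{n'}\binom{N'X+k}k^{n'}.
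\]
Let $\pi_k$ be the product of $\Pi_k$ with the inverse of $\Pi_k$ modulo $X^{n'}$. The polynomial $\Pi_k$ takes integer values on $\Z$, and that inverse has coefficients of $p$-adic norm at most $k^{n'}$. So $\pi_k$ is a combination of the $\binom Xi$, $i=O(k)$, with coefficients of norm at most $k^{n'}$.

Let $v$ be a vector of Laurent polynomials in $y$. Write $\|\cdot\|_\rho$ for the norm on $\{|u-1|\le\rho^\alpha,\ |y|=\rho\}$. The operator $\binom\theta i$ is $(y/x)^i\binom\nabla i$ or $\binom{\pm\nabla}i$, according to the point. Hence (a) gives
\begin{equation}\label{proj}
\|\mathfrak d\,\pi_k(\theta)v\|_\rho\le\rho^{-Ck}e^{o(k)} .
\end{equation}

\emph{Step 2: formal convergence.} Choose a basis of $(\cN/h\cN)\otimes\C_p((y))$ in which $\theta$ has no pole. By (d) there is an integer $C'$ such that, in this basis, the matrix of $\theta$ has entries in $\mathcal A=\C_p[[y,h/y^{C'}]]$. Let $\mathfrak m$ be the maximal ideal of $\mathcal A$. Choose $\nu$ so that $v$ lies in the $\theta$-stable module $\cM=y^{-\nu}\mathcal A^{n'}$.

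On $\cM/\mathfrak m^l\cM$ the eigenvalues of $\theta$ lie in $\frac1{N'}\Z$, and their ordinary absolute value is $O(l)$. This module is a quotient of a lattice in $(\cN/h^l\cN)\otimes\C_p((y))$, so its Jordan blocks have size at most $n'$. Hence for $l\le ck-C$ the operator $\pi_k(\theta)$ acts on it as the projector onto the generalized kernel of $\theta$.

It follows that $\pi_k(\theta)v$ converges in $\cM$ to a vector $\pi_\infty v$ killed by $\theta^{n'}$. Take $\alpha>C'$. Then, in the original basis,
\[
f_k=\mathfrak d\,(\pi_{k+1}-\pi_k)(\theta)v
\]
involves only monomials $(u-1)^iy^j$ with $\alpha i+j\ge ck-C$.

\emph{Step 3: analytic convergence.} Such a monomial has norm $\rho^{\alpha i+j}$. For $\rho<\rho'<1$ we obtain from \eqref{proj}
\[
\|f_k\|_\rho\le(\rho/\rho')^{ck-C}\,\|f_k\|_{\rho'}\le(\rho/\rho')^{ck-C}\,\rho'^{-Ck}e^{o(k)} .
\]
For $\rho'$ close to $1$ this decays exponentially. So $\mathfrak d\,\pi_\infty v$ converges for every norm $\|\cdot\|_\rho$. Its principal part in $y$ is therefore analytic on every $\Omega_\rho$.

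The generalized kernel of $\theta$ on $(\cN/h\cN)\otimes\C_p((y))$ is finite-dimensional. Choose finitely many $v$ such that the $\pi_\infty v$ span it modulo $h$. By successive approximation, they span over $\C_p[[h]]$ all vectors with entries in $\C_p((y))[[h]]$ that are killed by $\theta^{n'}$.

\emph{Step 4: linear algebra.} Let $\Phi$ be a horizontal section as in the statement. Each of its coefficients in $h$ is the sum of a constant and of its principal parts. By Step 3, $\Phi$ lies in the $\C_p((h))$-span of finitely many sections $\Psi_i$ that are analytic on every $\Omega_\rho$: the basis vectors, and the principal parts of the $\mathfrak d\,\pi_\infty v$ at the various points. Their expansions have entries in $\cO(U)[[h]]$.

The equation $\nabla\sum_i\gamma_i\Psi_i=0$ is a linear system in the $\gamma_i$. Its coefficients are the Mittag-Leffler coefficients of the $\mathfrak d\nabla\Psi_i$, and these lie in $\cO(D)\subset\C_p[[h]]$. So its solutions over $\C_p((h))$ are spanned by solutions with entries in $\cO(D)$.
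\end{proof}

\subsection{Frobenius antecedents}

\begin{theorem}\label{ante}
For $u\in D-\mu_{p^\infty}$ one has $V_u^\sss\cong(V^\dagger)^\sss$. If $m$ is a power of $p$ with $|t_j^m-t_j|<1$ for all $j$, then
\[
(\varphi_m^*V_m^\dagger)^\sss\cong(V^\dagger)^\sss .
\]
\end{theorem}

\begin{proof}
Let $J\subset\C[\pi_1(U)]$ be the annihilator of the semisimplified monodromy of $V$. By Theorem \ref{iso} and the Brauer--Nesbitt theorem, $J^n$ kills the formal monodromy representation of $M$ at $u=1$. Since $\pi_1(U)$ is finitely generated, $J^n$ has finite codimension.

Let $W$ be the regular singular connection with monodromy $(\C[\pi_1(U)]/J^n)^n$. Its constituents are among those of $V$. Send the $n$ generators to a basis of the formal local system, and apply \cite{De} modulo each power of $h$. We obtain a horizontal section of $\operatorname{Hom}(W,M)$ of rank $n$, with entries in $\cO(U)[[h]]$. By Proposition \ref{cont}, there is a horizontal section $\Psi$ of rank $n$ that is analytic on every $\Omega_\rho$: take a generic $\C_p$-linear combination of those provided.

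Choose a composition series of $W$ over $\C_p(x)$, with quotients $W_i$. Its image under $\Psi$ filters $M$ over the fraction field $\mathbb F$ of $\cO(\Omega_\rho)$. The $i$-th graded piece is a quotient of $W_i\otimes\mathbb F$, and its rank can be computed over $\C_p(x)((h))$.

Over that field $W_i$ is irreducible, because its reduction is. So each graded piece is either $0$ or $W_i\otimes\mathbb F$. By Lemma \ref{lat} at $h=0$, the $W_i$ that occur are exactly the constituents of $V$, with their multiplicities.

Now let $u_0\in D$, take $\rho$ close to $1$, and localize $\cO(\Omega_\rho)$ at the prime $(u-u_0)$. By Lemma \ref{lat}, the reduction of any $\nabla$-stable lattice in $M\otimes\mathbb F$ has the same semisimplification as $V$ over the fraction field of $\cO(X_\rho)$. By \S\ref{padicnot} the same holds over $\cO^\dagger$.

If $u_0$ is not a root of unity, we take the standard lattice, whose reduction is $V_{u_0}$. If $u_0$ is the image of $e^{2\pi i/m}$, we take the lattice of Proposition \ref{limit}. By Proposition \ref{solv}(c) it is stable, and its reduction is $\varphi_m^*V_m^\dagger$.
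\end{proof}

\section{The Frobenius structure}

\subsection{Proof of Theorem \ref{main}}
Assertion (i) follows from Proposition \ref{limit} and Theorem \ref{iso}. Assertion (ii) follows from Proposition \ref{solv} and Theorem \ref{ante}.

\emph{Proof of (iii).} There are infinitely many powers $m=1+kN$ of $p$ with $|t_j^m-t_j|<1$ for all $j$. The corresponding points $t^k$ have unit coordinates in the completion of $K$. Passing to a subsequence, we may assume that they converge to a point $c_\infty\in\T(\C_p)$. Since $c_{\infty,j}^Nt_j$ has the same reduction as $t_j$, this point lies in $\T^\circ$.

Apply Lemma \ref{etale} at $c_\infty$. A small polydisk around $c_\infty$ lifts to $S$, and for $\rho$ close to $1$ its product with $\pi^{-1}(X_\rho)$ lies in $\mathcal U$. On this affinoid the derivations along the polydisk act as bounded operators on the bundle. Their Taylor series therefore converge on a smaller polydisk, and identify the fibres.

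By \eqref{Wc}, the modules $(\pi^*V_m)^\sss$ are then isomorphic on $\pi^{-1}(X_\rho)$ for all large $m$ in our sequence. Now $V_m^\dagger$ is a direct summand of $\pi_*\pi^*V_m^\dagger$. So the constituents of these $V_m^\dagger$ belong to a fixed finite set. Hence there are $m<m'$ in the sequence with $(V_m^\dagger)^\sss\cong(V_{m'}^\dagger)^\sss$.

Put $Q=m'/m$. Pull-back is exact, so Theorem \ref{ante} gives
\[
(V^\dagger)^\sss\cong(\varphi_{m'}^*V_{m'}^\dagger)^\sss\cong(\varphi_Q^*\varphi_m^*V_m^\dagger)^\sss\cong(\varphi_Q^*V^\dagger)^\sss .
\]
Comparing lengths, we see that $\varphi_Q^*$ takes each constituent of $V^\dagger$ to an irreducible module. Therefore $\varphi_Q^*(V^\dagger)^\sss\cong(V^\dagger)^\sss$. By (ii) and \S\ref{padicnot}, $M_u^\sss$ is the $q$-deformation of $(V^\dagger)^\sss$, and it inherits this Frobenius structure.

\emph{Proof of (iv).} Let $E$ be a constituent of $V$ over $\overline\Q(x)$; it is still irreducible over $\C_p(x)$. It is solvable, has rational exponents, and has at most one singular point in each residue disk. Christol's transfer theorem (\cite{Ch}, cf.\ \cite[Ch.~VI]{DGS}) says that, on a singular residue disk, $E$ then has a basis, meromorphic at the singular point, in which $y\,d/dy$ acts by a constant matrix. We may assume that its eigenvalues do not differ by nonzero integers.

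On an annulus, every differential submodule of such a module is spanned by constant vectors, since after a Kummer cover the module is unipotent. Hence a submodule of $E^\dagger$ extends across the singular disks to an analytic subbundle on $\mathbb P^1$. It is algebraic by GAGA, so it is $0$ or $E^\dagger$.

If $V$ is irreducible, then so are $V^\dagger$, $V_u$ and $M_u$, and (iii) gives the last assertion. \qed

\subsection{Examples}
Global nilpotence and constancy of singularities are preserved by duals, subquotients, tensor products and the substitutions $x\mapsto tx$. The following operation is less obvious.

\begin{example}[Hadamard products]
Let $\mathcal L\in K(u)[x]\langle\sigma\rangle$, where $\sigma x=qx\sigma$. When $u$ is a root of unity of order $m$ prime to $N$, the skew field generated by $x$ and $\sigma$ has centre generated by $x^m$ and $\sigma^m$. The reduced norm of $\mathcal L$ is the characteristic polynomial of $\sigma^m$ on the associated module, up to a factor depending on $x^m$. So $\mathcal L$ is globally nilpotent when these norms have the form $f(x^m)(1-\sigma^m)^l$.

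Multiplying the coefficients of a series solution by $(u^a;q)_k/(u^b;q)_k$, with $a,b\in\Z$, corresponds to the automorphism
\[
x\longmapsto x\,\frac{1-u^a\sigma}{1-u^b\sigma},\qquad\sigma\longmapsto\sigma .
\]
It fixes the centre, hence preserves reduced norms. The denominators are cleared by factors $1-u^i\sigma$, of norm $1-\sigma^m$. Global nilpotence is therefore preserved. The zeros of the extreme coefficients in $\sigma$ are only multiplied by powers of $u$, so constant singularities remain constant.

Starting from $1-x$, we obtain the basic hypergeometric equations with rational parameters. Starting from
\[
\prod_j(1-x/t_j)\;-\;\prod_j(1-u^{a_j}x/t_j)\,\sigma ,
\]
we obtain $q$-analogues of the Jordan--Pochhammer equations, with arbitrary algebraic $t_j$. Theorem \ref{main} applies to these equations and to all subquotients of their tensor products.
\end{example}

\end{document}
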